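\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\usepackage{mathptmx}

\newcommand{\FF}{{\cal F}}
\newcommand{\PP}{{\cal P}}
\newcommand{\GG}{{\cal G}}
\newcommand{\BB}{{\cal B}}
\newcommand{\EE}{{\cal E}}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand\qed{\hfill$\Box$}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\begin{document}

\title{On the threshold in the Kolaitis--Pr\"omel--Rothschild theorem.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that almost all $K_{r+1}$-free graphs on $n$ vertices are $r$-partite for every $2\leq r\leq r_0-C\log\log n$, where $r_0=2\log_2 n-(2/\log 2)\sqrt{\log n}$, and that this breaks down when $r$ reaches $r_0$. This answers a question of Balogh and Samotij, who obtained the range $r\leq \log n/(121\log\log n)$ and suggested that it may extend to $(2-\varepsilon)\log_2 n$. In place of hypergraph containers, the proof uses the symmetry between vertices to reduce the problem to random graphs with independent edges.
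\end{abstract}
\vspace{0.5cm}

\section{Introduction}

Erd\H{o}s, Kleitman and Rothschild showed in \cite{EKR} that almost all triangle-free graphs are bipartite, and Kolaitis, Pr\"omel and Rothschild showed in \cite{KPR} that, for any fixed $r\geq 2$, almost all $K_{r+1}$-free graphs on $n$ vertices are $r$-partite. The case when $r$ grows with $n$ became accessible with the container method of \cite{BMS, ST}. Mousset, Nenadov and Steger \cite{MNS} found the logarithm of the number of $K_{r+1}$-free graphs up to $o(n^2/r)$ for $r$ up to the order $(\log n)^{1/4}$, and Balogh, Bushaw, Collares, Liu, Morris and Sharifzadeh \cite{BBCLMS} proved that almost all these graphs are $r$-partite for $r\leq (\log n)^{1/4}$. The largest range known to us, $r\leq \log n/(121\log\log n)$, is due to Balogh and Samotij \cite{BS}. They suggested that the statement may hold up to $(2-\varepsilon)\log_2 n$, which is nearly the clique number of a uniformly random graph, and pointed out that already the removal of the factor $\log\log n$ was likely to need a new approach. We will show that the statement does hold in this range, and we will locate the point where it stops being true up to an additive error $O(\log\log n)$.

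Given integers $n$ and $r\geq 2$, let $\FF$ be the set of $K_{r+1}$-free graphs on $[n]=\{1,\ldots,n\}$ and let $\PP\subseteq \FF$ be the set of $r$-partite graphs. Logarithms without a subscript are natural. We will write $\ell=\log n$ throughout the paper, and we define
\begin{equation}
r_0 = \frac{2\ell-2\sqrt{\ell}}{\log 2} = 2\log_2 n-\frac{2}{\log 2}\sqrt{\log n}.
\label{r0}
\end{equation}
Our main result is the following.
\begin{theorem}\label{ThMain}
There exists an absolute constant $C$ such that, if $n$ is large enough and
\begin{equation}
2\leq r\leq r_0-C\log\log n,
\label{range}
\end{equation}
then $|\FF\setminus\PP|\leq \exp(-n/\ell^5)\,|\PP|.$ In particular, almost all $K_{r+1}$-free graphs are $r$-partite.
\end{theorem}
This gives an asymptotic formula for $|\FF|$, see (\ref{count}) below, and it extends the estimate of \cite{MNS} to the range (\ref{range}), which addresses a question raised there. The second order term in (\ref{r0}) is not a loss in the proof.
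\begin{theorem}\label{ThSharp}
If $r_0\leq r\leq n/(2\log_2 n)$ then $|\PP|=o(|\FF|)$ as $n\to\infty$, uniformly over $r$. If, in addition, $r\leq 2\log_2 n$ then $|\PP|\leq \exp(-n^2/(20\ell^{3/2}))\,|\FF|$ for large $n$.
\end{theorem}
Some upper bound on $r$ is necessary here, because for $r\geq n$ every graph is $r$-partite. The value $r_0$ comes from a competition between two ways to avoid $K_{r+1}$. Making the graph $r$-partite costs about $1/r$ bits of entropy per pair of vertices. Lowering the edge density from $1/2$ to $(1-y)/2$ costs about $y^2/(2\log 2)$ bits per pair, and it removes the cliques once $n2^{-r/2}e^{-yr/2}$ is bounded. The two costs agree when $n2^{-r/2}$ is about $e^{\sqrt{\ell}}$, that is, near $r_0$. Most of the work in Theorem \ref{ThMain} is to show that nothing else, including any combination of the two, can do better.

The starting point is that a uniformly random element of $\FF$ is exchangeable. As a result, once we reveal the edges at a small fraction of the vertices, the edges inside a smaller set of vertices become almost independent. This is a finite form of the Aldous--Hoover representation \cite{Aldous, Hoover}. It is proved by the conditioning argument of Montanari \cite{Montanari} and Raghavendra and Tan \cite{RT}, which Kozma and Samotij \cite{KS} applied to lower tails of subgraph counts. The smaller set can be taken of size $n/\ell^{O(1)}$, so passing to it changes the relevant clique sizes only by $O(\log\log n)$, and the error in the approximation does not depend on $r$ at all. For independent edges we can use Janson's inequality, which stays effective for cliques of size close to $2\log_2 n$.

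Section \ref{SecExch} collects the general tools. In Section \ref{SecApprox}, we combine them with a weighted version of Tur\'an's theorem to show that very few graphs in $\FF$ are far from being $r$-partite. The remaining graphs are counted in Section \ref{SecExact}, which completes the proof of Theorem \ref{ThMain}, and Section \ref{SecSharp} contains the proof of Theorem \ref{ThSharp}.

\section{Exchangeable random graphs}\label{SecExch}

Let us first recall the two results that we will use without proof. Let $R$ be a random subset of a finite set that contains each element $e$ independently with probability $p_e$, and write $p(A)=\prod_{e\in A}p_e$. Janson's inequality \cite{Janson} states that, for any finite list of nonempty sets $A_i$, not necessarily distinct,
$$
\p\bigl(A_i\not\subseteq R \mbox{ for all } i\bigr)
\leq
\exp\Bigl(-\Bigl(\sum_i p(A_i)\Bigr)^2\Big/\sum_{i,j:\,A_i\cap A_j\neq\emptyset} p(A_i\cup A_j)\Bigr),
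$$
where the last sum is over ordered pairs and includes $i=j$. Given a probability distribution $\mu$ on sets, we can repeat each set $A$ in the list a number of times proportional to a rational approximation of $\mu(A)/p(A)$. In the limit, we get the following form of the inequality.
\begin{lemma}\label{LemJanson}
Let $A$ and $A'$ be i.i.d. random nonempty sets with $p(A)>0$, and let
$$
\Lambda=\e\,\frac{I(A\cap A'\neq\emptyset)}{p(A\cap A')}.
$$
Then $R$ contains none of the possible values of $A$ with probability at most $\exp(-1/\Lambda)$.
\end{lemma}

By an $r$-partition of a set we will mean an ordered partition into $r$ possibly empty parts, and a pair of vertices is \emph{internal} if both belong to the same part. The second result is F\"uredi's stability theorem \cite{Furedi}, in which we have bounded the Tur\'an number by $(1-1/r)M^2/2$.
\begin{lemma}\label{LemFuredi}
A $K_{r+1}$-free graph on $M$ vertices with at least $(1-1/r)M^2/2-t$ edges has an $r$-partition with at most $t$ internal edges.
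\end{lemma}

A random graph $G$ on $[n]$ is \emph{exchangeable} if its distribution is invariant under permutations of the vertices. We will write $G_{uv}$ for the indicator of the edge $uv$, $G[X]$ for the subgraph induced on $X$, and $\GG_a$ for the $\sigma$-algebra generated by all $G_{uv}$ with $\min(u,v)\leq a$. We denote by $\Ent$ the Shannon entropy in bits and by $h(x)=-x\log_2x-(1-x)\log_2(1-x)$ the binary entropy function. Given weights $W=(W_{uv})$ in $[0,1]$ on the pairs of a set $X$, let $\q_W$ be the distribution of the graph on $X$ whose edges are present independently with probabilities $W_{uv}$.

\begin{lemma}\label{LemCond}
Let $G$ be an exchangeable random $K_{r+1}$-free graph on $[n]$, and let $m\geq 2$ and $J\geq 1$ be integers with $Jm\leq n-2$. There exists $a\leq (J-1)m$ such that the random weights $W_{uv}=\e(G_{uv}\,|\,\GG_a)$ on the pairs of $X=\{a+1,\ldots,a+m\}$ satisfy
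\begin{equation}
\binom{n}{2}\,\e h(W_{uv})\geq \Ent(G)-Jmn
\label{Cond1}
\end{equation}
and
\begin{equation}
\e\bigl(-\log \q_W(K_{r+1}\mbox{\rm -free})\bigr)\leq \frac{m^2}{J}.
\label{Cond2}
\end{equation}
\end{lemma}
\textbf{Proof.} Take a set of $a\leq n-2$ vertices and a pair $uv$ disjoint from it. By exchangeability, the conditional entropy of $G_{uv}$ given the indicators of all the pairs that meet this set depends only on $a$, and we will call it $h_a$. The sequence $(h_a)$ is nonincreasing and takes values in $[0,1]$, so we can find $a\in\{0,m,\ldots,(J-1)m\}$ such that $h_a-h_{a+m}\leq 1/J$. For this $a$, we have $\e h(W_{uv})=h_a$, and subadditivity of entropy gives $\Ent(G)\leq an+\binom{n}{2}h_a$. This proves (\ref{Cond1}).

If $uv$ is a pair in $X$ then every other pair in $X$ meets $X\setminus\{u,v\}$. Therefore, by the chain rule,
$$
\Ent\bigl(G[X]\,|\,\GG_a\bigr)\geq \binom{m}{2}h_{a+m-2}\geq \binom{m}{2}h_{a+m}.
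$$
The measure $\q_W$ is the product of the marginals of the conditional distribution of $G[X]$ given $\GG_a$. Hence the relative entropy of this conditional distribution with respect to $\q_W$ has expectation
$$
\binom{m}{2}h_a-\Ent\bigl(G[X]\,|\,\GG_a\bigr)\leq \frac{1}{J}\binom{m}{2}.
$$
By Jensen's inequality, a distribution concentrated on an event $\EE$ has relative entropy at least $-\log_2\q_W(\EE)$ with respect to $\q_W$. Since $G[X]$ is always $K_{r+1}$-free, (\ref{Cond2}) follows.
\qed

\medskip
\noindent
Lemma \ref{LemCond} describes only a small part of the graph, so we will need a way to return to the whole graph. Let us say that a graph on $[n]$ is \emph{$\gamma$-far} if each of its $r$-partitions has more than $\gamma n^2$ internal edges. Goldreich, Goldwasser and Ron \cite{GGR} showed that this property can be detected on a small sample, and Alon and Krivelevich \cite{AK} improved the size of the sample. Since our $r$ and $\gamma$ depend on $n$, we include their argument, with crude constants.

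\begin{lemma}\label{LemTest}
Let $T=\lceil 2r/\gamma\rceil+1$, $b=\lceil 6T\gamma^{-1}\log r\rceil$ and $Tb\leq q\leq n$. In a $\gamma$-far graph, a uniformly random set of $q$ vertices induces an $r$-partite subgraph with probability at most $1/2$.
\end{lemma}
\textbf{Proof.} Consider any sequence of assignments of colours from $[r]$ to vertices, and let $L(v)$ be the set of colours that have not been assigned to a neighbour of $v$. Call $v$ \emph{restricting} if every $c\in L(v)$ belongs to $L(w)$ for at least $\gamma n/2$ neighbours $w$ of $v$. There are always at least $\gamma n/2$ restricting vertices. Indeed, otherwise we could give each non-restricting vertex a colour $c\in L(v)$ that violates the above condition, colour the other vertices arbitrarily, and get at most $\gamma n^2/4+\gamma n^2/2$ monochromatic edges.

It is enough to prove the lemma for $T$ batches of $b$ independent uniform vertices, since these can be completed to a uniform set of size $q$. For each $(c_1,\ldots,c_T)\in[r]^T$, consider the procedure that, at step $i$, finds the first vertex $v_i$ in batch $i$ that is restricting for the previous assignments, and assigns to it the colour $c_i$. The probability that one of these procedures fails to find a restricting vertex at some step is at most $Tr^Te^{-\gamma b/2}\leq r^{-T}\leq 1/2$.

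Suppose that none of them fails and the sample has a proper colouring. Since $v_i$ depends on the colours only through $c_1,\ldots,c_{i-1}$, we can recursively take $c_i$ to be the colour of $v_i$ in this colouring. Then $c_i\in L(v_i)$ at step $i$, so every step decreases $\sum_w|L(w)|$ by at least $\gamma n/2$. This is impossible, because the sum starts at $rn<T\gamma n/2$.
\qed

\section{Approximate structure}\label{SecApprox}

In this section and the next one, $n$ is larger than a suitable absolute constant and
\begin{equation}
\gamma=\ell^{-16},\quad \delta=\ell^{-300},\quad \kappa=1+\ell^{-1/2},\quad
M=\lceil \delta^{-1}\rceil,\quad J=\lceil\delta^{-6}\rceil,\quad m=\lfloor \delta n/J\rfloor.
\label{param}
\end{equation}
Then $M\leq 2/\delta$ and $m\geq \delta^7n/3$. We will assume that (\ref{range}) holds with $C=7200/\log 2$, which means that $r\geq 2$ and
\begin{equation}
2^{r/2}e^{\sqrt{\ell}}\leq \delta^{12}n.
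\label{range2}
\end{equation}
In particular, $(r+4)\log 2\leq 2\ell$ and $r+1\leq 3\ell$. The goal of this section is the following.

\begin{theorem}\label{ThApprox}
The number of $\gamma$-far graphs in $\FF$ is less than $2^{(1-1/r)\binom{n}{2}-n}$.
\end{theorem}

Given weights $W$ in $[0,1]$ on pairs of vertices, let us denote $y_{uv}=\max(1-2W_{uv},0)$. We will say that a set $K$ of $r+1$ vertices is \emph{good} if
\begin{equation}
W_{uv}\geq\delta \mbox{ for all pairs $uv$ in $K$, \ and }\ \sum_{uv\subseteq K}y_{uv}^2\leq 2\kappa\ell,
\label{good}
\end{equation}
where the sum is over unordered pairs. The proof rests on two facts about nonrandom weights. The first one is that, when good sets are common, it is very unlikely to see no clique.

\begin{lemma}\label{LemGood}
Let $W$ be weights on the pairs of a set $X$ of size $m$. If at least a fraction $\delta$ of the subsets of $X$ of size $M$ contain a good set then
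$
\q_W(K_{r+1}\mbox{\rm -free})\leq \exp(-\delta^5m^2).
$
\end{lemma}
The second one is that avoiding good sets costs about $1/r$ bits per pair or more, with near equality only if the weights are nearly $r$-partite.

\begin{lemma}\label{LemStab}
Let $W$ be weights on the pairs of a set $U$ of size $M$, and let
\begin{equation}
Z=\frac{2}{M^2}\sum_{uv\subseteq U}\bigl(1-h(W_{uv})\bigr)-\frac1r+\frac1M+h(\delta).
\label{DefZ}
\end{equation}
If $U$ contains no good set then $Z\geq 0$ and $U$ has an $r$-partition in which the total weight of the internal pairs is at most $M^2(\delta+\ell^2Z)$.
\end{lemma}
Let us first see how these two facts fit together.

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThApprox}} \emph{(assuming Lemmas \ref{LemGood} and \ref{LemStab})}. Suppose that the set $\BB$ of $\gamma$-far graphs in $\FF$ satisfies $\log_2|\BB|\geq (1-1/r)\binom n2-n$. A uniformly random graph $G$ from $\BB$ is exchangeable, so Lemma \ref{LemCond} provides a set $X$ and random weights $W$. Since $Jm\leq\delta n$, (\ref{Cond1}) gives
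\begin{equation}
\e\bigl(1-h(W_{uv})\bigr)\leq \frac1r+3\delta.
\label{cost}
\end{equation}
By (\ref{Cond2}) and Markov's inequality, the conclusion of Lemma \ref{LemGood} holds with probability at most $\delta$, and so the same is true for its assumption. Let $U$ be a uniformly random subset of $X$ of size $M$, independent of $G$, and let $\EE$ be the event that $U$ contains no good set. We have shown that $\p(\EE^c)\leq 2\delta$. The random variable $Z$ in (\ref{DefZ}) satisfies $Z\geq-1$ and, by (\ref{cost}), $\e Z\leq 4\delta+h(\delta)$. Therefore,
$$
\e Z I(\EE)\leq 6\delta+h(\delta).
$$
Let us choose an $r$-partition of $U$ as a function of $W$ and $U$, using Lemma \ref{LemStab} on the event $\EE$ and arbitrarily otherwise. Since $W_{uv}$ is the conditional probability of the edge $uv$ given $\GG_a$ and $U$, the expected number of internal edges of $G[U]$ is at most
$$
M^2\Bigl(\delta+\ell^2\bigl(6\delta+h(\delta)\bigr)+2\delta\Bigr)\leq \binom{M}{2}\sqrt{\delta}.
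$$
Now, let $S$ be a uniformly random subset of $U$ of size $q=\lfloor\ell^{51}\rfloor$. The expected number of internal edges inside $S$ is at most $q^2\sqrt{\delta}\leq \ell^{-48}$, so $G[S]$ is $r$-partite with probability at least $1-\ell^{-48}$. Since $S$ is independent of $G$ and $G$ is exchangeable, this probability does not change if we replace $S$ by a uniformly random subset of $[n]$ of size $q$. However, $G$ is always $\gamma$-far and, in the notation of Lemma \ref{LemTest}, $Tb=O(\ell^{50}\log\ell)\leq q$. So the probability is at most $1/2$, which is a contradiction.
\qed

\medskip
\noindent
It remains to prove the two lemmas. The first proof is the only place where the precise form of (\ref{range2}) is needed. Collecting one configuration from each of many small subsets is the supersaturation argument of Erd\H{o}s and Simonovits \cite{ES}.

\medskip
\noindent
\textbf{Proof of Lemma \ref{LemGood}.} Let us write $W(S)=\prod_{uv\subseteq S}W_{uv}$ and $\lambda=\log(1/\delta)=300\log\ell$. We begin by showing that every subset $S$ of size $s\geq 2$ of a good set satisfies
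\begin{equation}
\frac{1}{W(S)}\leq \frac{1}{\delta}\bigl(8\delta^9n\bigr)^{s-2}.
\label{WS}
\end{equation}
This is clear for $s=2$, so let $s\geq 3$. If $\delta\leq W_{uv}\leq 1/2$ and $y=y_{uv}$ then $\xi=-\log(1-y)$ is at most $\lambda-\log 2$ and
$$
\xi=y+y^2\sum_{k\geq0}\frac{y^k}{k+2}\leq y+y^2\Bigl(\frac12+\xi\Bigr)\leq y+\lambda y^2.
$$
Thus, $\log(1/W_{uv})\leq \log 2+y_{uv}+\lambda y_{uv}^2$ for all pairs in $S$, the case $W_{uv}>1/2$ being trivial. Set aside one pair of $S$, which contributes a factor at most $1/\delta$ to the left hand side of (\ref{WS}), and denote the sum of $\log(1/W_{uv})$ over the other $(s-2)(s+1)/2$ pairs by $(s-2)f$. Then $f\leq (s+1)\lambda/2$ and also, by (\ref{good}) and the Cauchy--Schwarz inequality,
\begin{equation}
f\leq \frac{s+1}{2}\log 2+\Bigl(\kappa\ell\,\frac{s+1}{s-2}\Bigr)^{1/2}+\frac{2\kappa\ell\lambda}{s-2}.
\label{fbound}
\end{equation}
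If $s\leq\ell$ then $f\leq \ell/2$, by the first bound for $s\leq\ell^{3/4}$ and by (\ref{fbound}) otherwise, so $e^f\leq\sqrt n\leq 8\delta^9n$. If $\ell<s\leq r+1$ then the last two terms in (\ref{fbound}) are at most $\sqrt\ell+1$ and $3\lambda$, and (\ref{range2}) gives
$$
e^f\leq 2e\,2^{r/2}e^{\sqrt\ell}\,\delta^{-3}\leq 8\delta^9n.
$$
This proves (\ref{WS}).

In each subset of $X$ of size $M$ that contains a good set, let us fix one such set. Choose one of these subsets uniformly at random, let $K$ be its good set, and let $K'$ be an independent copy of $K$. By assumption, $\p(S\subseteq K')\leq\delta^{-1}(M/m)^{|S|}$ for any $S\subseteq X$. We apply Lemma \ref{LemJanson} with $A$ equal to the set of pairs in $K$. Summing over the possible values $S\subseteq K$ of $K\cap K'$ and using (\ref{WS}), we get
$$
\Lambda\leq \e\sum_{S\subseteq K,\,|S|\geq2}\frac{(M/m)^{|S|}}{\delta\, W(S)}
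\leq \frac{1}{\delta^2}\Bigl(\frac{3\ell M}{m}\Bigr)^2\sum_{s\geq2}\Bigl(\frac{24\ell M\delta^9n}{m}\Bigr)^{s-2}.
$$
The ratio of the geometric series is at most $144\ell\delta\leq1/2$. Hence $\Lambda\leq 72\ell^2\delta^{-4}m^{-2}\leq\delta^{-5}m^{-2}$, as required.
\qed

\medskip
\noindent
To prove Lemma \ref{LemStab}, we need to rule out weights that avoid good sets partly by forbidding pairs and partly by lowering the density. This is the purpose of the following extension of Tur\'an's theorem, whose proof starts with the argument of Motzkin and Straus \cite{MS}.

\begin{lemma}\label{LemTuran}
Let $D$ be a graph on a finite set $U$, and let $(B_{uv})_{u,v\in U}$ be a nonnegative symmetric matrix equal to $1$ on the diagonal and on the edges of $D$. Suppose that, for every independent set of $D$ of size $r+1$, the average of $B_{uv}$ over its pairs of distinct vertices is at least $1/(r-1)$. Then
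$$
\frac{1}{|U|^2}\sum_{u,v\in U}B_{uv}\geq\frac1r.
$$
\end{lemma}
\textbf{Proof.} Among the probability vectors $\varphi$ on $U$ that minimize $\sum_{u,v}B_{uv}\varphi_u\varphi_v$, take one with the smallest support. It is enough to show that the minimum is at least $1/r$. If $uv$ is an edge of $D$ then $B_{uu}+B_{vv}-2B_{uv}=0$, so the quadratic form changes linearly when we move mass between $u$ and $v$. If both $u$ and $v$ were in the support, we could remove one of them without increasing the form. Hence the support of $\varphi$ is independent in $D$.

Let $R$ be a random set that contains each $u$ independently with probability $\min(1,2r\varphi_u)$, and let $Y=|R|$. Since $\min(1,2x)\geq 2x-x^2$, we have $\e Y\geq 2r-r^2\sum_u\varphi_u^2$. If $Y\geq r+1$ then, averaging the assumption over the subsets of $R$ of size $r+1$,
$$
\sum_{u,v\in R,\,u\neq v}B_{uv}\geq\frac{Y(Y-1)}{r-1}\geq\frac{Y^2}{r}\geq4(Y-r).
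$$
The left hand side is also at least $4(Y-r)$ when $Y\leq r$. Taking expectations, we obtain
$$
4r^2\sum_{u\neq v}B_{uv}\varphi_u\varphi_v\geq 4r-4r^2\sum_u\varphi_u^2,
$$
which is the desired inequality.
\qed

\medskip
\noindent
\textbf{Proof of Lemma \ref{LemStab}.} Let $D$ be the graph of pairs with $W_{uv}<\delta$. We set $B_{uv}=1$ on the diagonal and on $D$, and $B_{uv}=y_{uv}^2/(2\kappa\log2)$ for all other pairs. An independent set $K$ of $D$ of size $r+1$ must violate the second condition in (\ref{good}), so
\begin{equation}
\sum_{uv\subseteq K}B_{uv}>\frac{\ell}{\log2}\geq\frac{r+4}{2}\geq\frac{1}{r-1}\binom{r+1}{2}.
\label{heavy}
\end{equation}
Let us write the number of edges of $D$ as $dM^2/2$, and the sum of $B_{uv}$ over all other unordered pairs of distinct vertices as $xM^2/2$. By Lemma \ref{LemTuran}, $1/M+d+x\geq1/r$. On the edges of $D$ we have $1-h(W_{uv})\geq1-h(\delta)$, while for the other pairs Pinsker's inequality gives
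$$
1-h(W_{uv})\geq\frac{(1-2W_{uv})^2}{2\log2}\geq\kappa B_{uv}.
$$
Therefore,
$$
Z\geq\Bigl(\frac1M+d+x-\frac1r\Bigr)+(\kappa-1)x.
$$
Both terms on the right hand side are nonnegative, which implies that
\begin{equation}
Z\geq0,\qquad x\leq\sqrt\ell\,Z,\qquad \frac1M+d\leq\frac1r+Z.
\label{Zcons}
\end{equation}
Let $\Gamma$ be the graph of pairs outside $D$ with $B_{uv}\leq1/r$. It is $K_{r+1}$-free by (\ref{heavy}). At most $rxM^2/2$ pairs belong to neither $D$ nor $\Gamma$, so the number of edges of $\Gamma$ is at least
$$
\frac{M^2}{2}\Bigl(1-\frac1M-d-rx\Bigr)\geq\frac{M^2}{2}\Bigl(1-\frac1r-Z-rx\Bigr).
$$
By Lemma \ref{LemFuredi}, there is an $r$-partition of $U$ with at most $(Z+rx)M^2/2$ internal edges of $\Gamma$. The pairs in $D$ have weight less than $\delta$ and all other pairs have weight at most $1$. So the total weight of the internal pairs is at most $(\delta+Z+2rx)M^2/2$, and it remains to use (\ref{Zcons}) and $r\leq3\ell$.
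\qed

\section{Near an $r$-partite graph}\label{SecExact}

We now turn to the graphs in $\FF$ that have an $r$-partition with at most $\gamma n^2$ internal edges. We will split them according to the maximum internal degree and apply Janson's inequality in each case, following the scheme used for sparse graphs and fixed $r$ in \cite{OPT, BMSW}.

For an $r$-partition $\Pi=(V_1,\ldots,V_r)$ of $[n]$, let
\begin{equation}
e(\Pi)=\Bigl(1-\frac1r\Bigr)\frac{n^2}{2}-\frac12\sum_{i\leq r}\Bigl(|V_i|-\frac nr\Bigr)^2
\label{ePi}
\end{equation}
be the number of pairs that are not internal, and let $G_\Pi$ be the random graph that contains each of these pairs independently with probability $1/2$. The average of $e(\Pi)$ over all $r^n$ partitions equals $(1-1/r)\binom n2$, so
\begin{equation}
|\PP|\geq2^{(1-1/r)\binom n2}.
\label{Plower}
\end{equation}
We will call $\Pi$ \emph{balanced} if $|V_i|\geq n/(2r)$ for all $i\leq r$. Let us check that summing over balanced partitions overcounts $\PP$ essentially only by the order of the parts.

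\begin{lemma}\label{LemUnique}
As $n\to\infty$, uniformly over $2\leq r\leq3\ell$,
$$
\sum_{\Pi\ \mathrm{balanced}}2^{e(\Pi)}\leq(1+o(1))\,r!\,|\PP|.
$$
\end{lemma}
\textbf{Proof.} It is enough to show that, for balanced $\Pi$, the graph $G_\Pi$ has exactly $r!$ proper colourings with colours in $[r]$ with probability $1-o(1)$. Let $t=\lceil4\ell\rceil$. With probability at least $1-n^{2t}2^{-t^2}=1-o(1)$, there is an edge between any two sets of size $t$ that lie in two different parts. By Chernoff's bound, with probability $1-o(1)$ every vertex has more than $rt$ neighbours in each part other than its own.

Suppose that both properties hold, and consider a proper colouring. Say that a colour dominates a part if it appears there at least $t$ times. Every part is dominated by some colour and no colour dominates two parts, so each $V_i$ is dominated by exactly one colour $c_i$, and these are all the colours. At most $rt$ vertices of $V_i$ have a colour other than $c_i$, so every vertex outside $V_i$ has a neighbour of colour $c_i$. Thus $c_i$ appears only in $V_i$, which means that the colour classes are the parts of $\Pi$.
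\qed

\medskip
\noindent
\textbf{Proof of Theorem \ref{ThMain}.} By Theorem \ref{ThApprox} and (\ref{Plower}), there are at most $2^{-n}|\PP|$ graphs in $\FF$ that are $\gamma$-far. For every other graph in $\FF\setminus\PP$, choose an \emph{optimal} $r$-partition $\Pi$, that is, one with the fewest internal edges, and let $H$ be the graph of internal edges. Then $H$ has between $1$ and $\gamma n^2$ edges, so there are at most
\begin{equation}
n^{2\gamma n^2}=\exp\bigl(2n^2/\ell^{15}\bigr)
\label{numH}
\end{equation}
possibilities for $H$. By (\ref{ePi}) and (\ref{Plower}), the number of graphs for which $\Pi$ is not balanced is at most
\begin{equation}
\exp\bigl(2n^2/\ell^{15}\bigr)\sum_{\Pi\ \mathrm{not\ balanced}}2^{e(\Pi)}
\leq \exp\bigl(2n^2/\ell^{15}\bigr)\,r^n\,2^{n-n^2/(8r^2)}|\PP|\leq2^{-n}|\PP|.
\label{unbal}
\end{equation}
Let us now fix a balanced $\Pi$. The number of graphs corresponding to $\Pi$ and $H$ is at most $2^{e(\Pi)}P(H)$, where $P(H)$ is the probability that $G_\Pi\cup H$ is $K_{r+1}$-free and $\Pi$ is optimal for it. To estimate $P(H)$, we will use that, if $0<z\leq 2^{-r/2-2}$, then
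\begin{equation}
\sum_{s=2}^{r}z^s2^{\binom s2}=2z^2\sum_{s=2}^r\bigl(z2^{(s+1)/2}\bigr)^{s-2}\leq4z^2,
\qquad
\sum_{s=1}^{r}z^s2^{\binom s2}=z\sum_{s=1}^r\bigl(z2^{s/2}\bigr)^{s-1}\leq2z.
\label{sums}
\end{equation}
By (\ref{range2}), this applies to all $z\leq\ell^{8}/n$. Let $\Delta=\lceil n/\ell^6\rceil$.

\medskip
\noindent
\emph{Step 1.} Suppose that some vertex $v$ has degree at least $\Delta$ in $H$. If $\Pi$ is optimal then $v$ has at least $\Delta$ neighbours in every part, since otherwise moving $v$ would reduce the number of internal edges. If the graph is also $K_{r+1}$-free then there are sets $A_i\subseteq V_i$ of size $\Delta$ such that $G_\Pi$ has no clique with one vertex in each $A_i$. There are at most $2^n$ choices of these sets. For a fixed choice, pick a uniformly random vertex in each $A_i$ and apply Lemma \ref{LemJanson} to the set of pairs of these $r$ vertices. Two independent samples have $s$ common vertices with probability at most $(r/\Delta)^s$, so (\ref{sums}) gives $\Lambda\leq4r^2/\Delta^2$. Therefore,
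$$
P(H)\leq2^n\exp\Bigl(-\frac{\Delta^2}{4r^2}\Bigr)\leq2^n\exp\Bigl(-\frac{n^2}{36\ell^{14}}\Bigr).
$$
By (\ref{numH}), the sum of $P(H)$ over all such $H$ is at most $2^{-n}$.

\medskip
\noindent
\emph{Step 2.} Suppose that all degrees in $H$ are less than $\Delta$, and let $\nu$ be the size of a largest matching in $H$, so that $1\leq\nu\leq n/2$. Every edge of $H$ meets one of the $2\nu$ matched vertices, so $H$ is determined by these vertices and their neighbourhoods. For a given $\nu$, this leaves at most $n^{2\nu\Delta}\leq\exp(4\nu n/\ell^5)$ possibilities for $H$.

One of the parts contains $k\geq\nu/r$ disjoint edges of $H$. Pick one of these $k$ edges uniformly at random, and a uniformly random vertex in each of the other $r-1$ parts. Let $A$ consist of all pairs of these $r+1$ vertices except for the edge of $H$. If $G_\Pi\cup H$ is $K_{r+1}$-free then $G_\Pi$ contains none of the possible values of $A$. Two independent samples have $s$ common vertices in the other parts with probability at most $z^s$, where $z=2r^2/n$. In this case $|A\cap A'|=\binom s2$ if they use different edges of $H$, and $|A\cap A'|=\binom s2+2s$ if they use the same edge, which happens independently with probability $1/k$. By (\ref{sums}),
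$$
\Lambda\leq\sum_{s=2}^{r-1}z^s2^{\binom s2}+\frac1k\sum_{s=1}^{r-1}(4z)^s2^{\binom s2}
\leq\frac{16r^4}{n^2}+\frac{16r^3}{\nu n}\leq\frac{16r^4}{\nu n}.
$$
By Lemma \ref{LemJanson}, the sum of $P(H)$ over all $H$ considered in this step is at most
$$
\sum_{\nu\geq1}\exp\Bigl(\frac{4\nu n}{\ell^5}-\frac{\nu n}{16r^4}\Bigr)\leq\exp\Bigl(-\frac{2n}{\ell^5}\Bigr).
$$

\medskip
\noindent
Summing over balanced $\Pi$ with the help of Lemma \ref{LemUnique}, and adding the graphs that were set aside at the beginning, we get
$$
|\FF\setminus\PP|\leq\Bigl(2^{1-n}+2\,r!\,\bigl(2^{-n}+e^{-2n/\ell^5}\bigr)\Bigr)|\PP|.
$$
Since $r!\leq\exp(\ell^2)$, the right hand side is at most $\exp(-n/\ell^5)|\PP|$.
\qed

\medskip
\noindent
Let us also record the resulting count. A graph that has a balanced partition with no internal edges has at least $r!$ of them, so (\ref{unbal}) shows that the bound in Lemma \ref{LemUnique} is an asymptotic equality. Together with Theorem \ref{ThMain}, this gives, uniformly in the range (\ref{range}),
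\begin{equation}
|\FF|=\frac{1+o(1)}{r!}\sum_{n_1+\ldots+n_r=n}\frac{n!}{n_1!\cdots n_r!}\,2^{\sum_{i<j}n_in_j}.
\label{count}
\end{equation}

\section{Proof of Theorem \ref{ThSharp}}\label{SecSharp}

We no longer assume (\ref{range}). There are two cases, depending on whether the edge density needs to be lowered at all.

\medskip
\noindent
\emph{Step 1.} Suppose that $r_0\leq r\leq2\log_2n$. Let $G$ be the random graph on $[n]$ with independent edges of probability $p=(1-y)/2$, where $y=2(\sqrt\ell-1)/r$. Since $r\geq r_0$, we have $n2^{-r/2}\leq e^{\sqrt\ell}$ and
$$
np^{r/2}\leq n2^{-r/2}e^{-yr/2}\leq e.
$$
Hence, for large $n$,
$$
\p(G\notin\FF)\leq\binom{n}{r+1}p^{\binom{r+1}{2}}\leq\frac{e^{r+1}}{(r+1)!}\leq\frac1n.
$$
Conditioning on whether $G\in\FF$, we get
\begin{equation}
\binom n2h(p)=\Ent(G)\leq1+\log_2|\FF|+\frac1n\binom n2\leq\log_2|\FF|+n.
\label{Flower}
\end{equation}
On the other hand, (\ref{ePi}) implies that $|\PP|\leq r^n2^{(1-1/r)n^2/2}$. To compare the two bounds, we use that
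$$
\bigl(1-h(p)\bigr)\log2=\sum_{k\geq1}\frac{y^{2k}}{2k(2k-1)}\leq\frac{y^2}{2}+y^4.
$$
Since $r\log2\geq2\ell-2\sqrt\ell$ and $r^2y^4=O(1)$,
$$
\Bigl(h(p)-1+\frac1r\Bigr)\log2\geq\frac{r\log2-2(\sqrt\ell-1)^2-r^2y^4}{r^2}
\geq\frac{2\sqrt\ell-O(1)}{r^2}\geq\frac{1}{9\ell^{3/2}}.
$$
Together with (\ref{Flower}), this shows that, for large $n$,
$$
\log\frac{|\FF|}{|\PP|}\geq\frac{1}{9\ell^{3/2}}\binom n2-O(n\log\ell)\geq\frac{n^2}{20\ell^{3/2}}.
$$

\medskip
\noindent
\emph{Step 2.} Suppose that $2\log_2n\leq r\leq n/(2\log_2n)$, and let $k=\lceil2\log_2n\rceil$. In a uniformly random graph on $[n]$, the expected number of cliques of size $k$ is at most $2^{k/2}/k!=o(1)$, and the same holds for independent sets. A graph with no clique of size $k$ belongs to $\FF$, while every graph in $\PP$ has an independent set of size $\lceil n/r\rceil\geq k$. So $\FF$ contains almost all graphs on $[n]$ and $\PP$ contains almost none of them.
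\qed

\end{document}
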